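\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry,hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{Assumption}{Assumption}
\newtheorem*{Remark}{Remark}
\newtheorem*{Notation}{Notation}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathscr H}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\dist}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title[Boundary and extremal fluctuations for Hastings-Levitov growth]{Boundary and extremal fluctuations for Hastings-Levitov planar growth}
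\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the boundary of HL($0$) clusters as the particle capacity $c$ tends to $0$. We first show that Silvestri's functional central limit theorem, which concerns the exterior of the cluster, extends to the unregularised boundary values, in every Sobolev space of negative order. We then prove that the outer radius $r_n$ of the cluster with $n$ particles satisfies
\[
\frac{\log r_n-nc}{\sqrt c}=\frac1{\sqrt2}\log\frac1c-\frac{3}{2\sqrt2}\log\log\frac1c+O_{\bbP}(1)
\]
when $nc\to t\in(0,\infty]$. For slits, and whenever the rescaled particle has a limit, the last term converges in law to a Gumbel variable, shifted by the logarithm of the critical multiplicative chaos of the limiting fluctuation field.
\end{abstract}

\maketitle

\section{Introduction}
Hastings and Levitov \cite{HL} proposed in 1998 to describe planar aggregation by composing random conformal maps, one for each particle. We are concerned here with HL($0$), the member of their family in which these maps are independent and identically distributed.

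Write $\T$ for the unit circle and $D_0=\{|z|>1\}\cup\{\infty\}$. A particle is a compact connected set $P\subset\{|z|\ge1\}$ containing $1$, for which $D=D_0\setminus P$ is a simply connected domain. It is encoded by the conformal isomorphism $F:D_0\to D$ with $F(z)/z\to e^c$ at infinity, and $c>0$ is called its capacity. Given independent uniform angles $(\Theta_k)_{k\ge1}$, put
\[
F_k(z)=e^{i\Theta_k}F(e^{-i\Theta_k}z),\qquad \Phi_n=F_1\circ\cdots\circ F_n .
\]
The cluster $K_n$ is the complement of $\Phi_n(D_0)$. We let $c\to0$ along a sequence of particles satisfying the geometric hypothesis of \cite{NT,Sil}, which is Assumption \ref{A1} below. The basic example is the slit $P=[1,1+\delta]$.

Norris and Turner \cite{NT} proved that $K_n$ is then close to the disc of radius $e^{nc}$. Silvestri \cite{Sil} identified the first correction away from the cluster: the process
\[
\cF_c(t,z)=\frac1{\sqrt c}\Big(\log\frac{\Phi_{\lfloor t/c\rfloor}(z)}z-\lfloor t/c\rfloor c\Big)
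\]
converges in law, locally uniformly in $z\in D_0$, to
\begin{equation}\label{limit}
\cF(t,z)=\sum_{j\ge1}\big(A_j(t)+iB_j(t)\big)z^{-j}.
\end{equation}
Here the $A_j,B_j$ are independent Ornstein-Uhlenbeck processes started from $0$, with relaxation rate $j$ and stationary variance $1/j$. We write $\cF(\infty,\cdot)$ for the series \eqref{limit} with stationary coefficients.

This mode of convergence does not see the boundary of the cluster, and two questions about the boundary are raised in \cite[Sections 6 and 7]{Sil}. Do the boundary values of $\cF_c$ converge in Sobolev spaces of negative order? And how does the outer radius
\[
r_n=\max\{|z|:z\in K_n\}
\]
fluctuate around $e^{nc}$? We answer both.

\subsection*{Boundary fluctuations}
Our first result upgrades the topology in the main theorem of \cite{Sil}, under the same hypotheses.

\begin{Theorem*}[Boundary fluctuations]
For every $s>0$, the restriction of $\cF_c$ to $\T$ converges in law to the boundary values of $\cF$, in the Skorokhod space $D([0,\infty),H^{-s}(\T))$.
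\end{Theorem*}

The range of $s$ is optimal, since for $t>0$ the limit is almost surely not in $L^2(\T)$. Theorem \ref{Tbdry} gives a stronger statement, in weighted supremum norms.

\subsection*{Extremal fluctuations}
The outer radius depends on all scales down to that of a single particle, so its behaviour cannot be read off from a limit theorem for the field. Set
\[
m(\tau)=\sqrt2\,\tau-\frac3{2\sqrt2}\log\tau,\qquad m_c=m\big(\log c^{-1/2}\big),
\]
and for $t\in(0,\infty]$ define, as a limit in law,
\begin{equation}\label{Zt}
\cZ_t=\lim_{\s\to0}\ \s\sqrt{\log(1/\s)}\int_0^{2\pi}e^{\sqrt2\Re\cF(t,e^{\s+ia})}\dd a .
\end{equation}
Up to a deterministic factor, this is the mass of the critical multiplicative chaos of $\Re\cF(t,\cdot)$ on $\T$. We check in Lemma \ref{LZ} that the limit exists and lies in $(0,\infty)$.

\begin{Theorem*}[Extremal fluctuations]
Let $c\to0$ and $nc\to t\in(0,\infty]$. Then $c^{-1/2}(\log r_n-nc)-m_c$ is tight. If the particles are slits, or more generally have a scaling limit, there is a constant $\kappa$ such that, for all $x\in\R$,
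\[
\bbP\Big(\frac{\log r_n-nc}{\sqrt c}-m_c\le x\Big)\longrightarrow\E\exp\big(-\cZ_t\,e^{-\sqrt2(x-\kappa)}\big).
\]
\end{Theorem*}

See Theorem \ref{Tmax} for the exact formulation. The shape of the particle enters only through $\kappa$, and $t$ enters only through $\cZ_t$.

The boundary field is not Gaussian, and its scales are coupled through the composition of maps. We deal with this by replacing the maximum with a free energy, and exchanging the particles one by one for independent Gaussian fields. The error in each exchange is an average under a Gibbs \emph{probability} measure, so no union bound over the circle is needed. As a result, all scales above $T$ particle diameters can be made Gaussian at a cost $O(T^{-1/10})$, uniformly in $c$ and $n$. The remaining scales form a local perturbation, which only shifts the limit.

\subsection*{Overview of related work}
The estimates of \cite{NT} locate the outer radius with an error of order $c^{1/3}$, up to logarithms. Norris, Silvestri and Turner \cite{NST1} obtained bounds which reduce this to $c^{1/2-\e}$. In \cite{NST1,NST2} they also extended the fluctuation theorem to regularised models with feedback, again for locally uniform convergence outside the disc.

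The work closest to our second theorem is that of Berger and Procaccia \cite{BP} on the stationary, half-plane version of HL($0$) introduced in \cite{BPT}. They study the logarithmic correlations of its boundary field, and bound the maximal fluctuation from above by an unspecified multiple of the logarithm of the system size. To our knowledge, not even the leading constant had been determined in either geometry. Other recent papers on HL($0$), such as \cite{CLPZ,FSZ}, address the genealogy of the cluster.

The centring $m(\tau)$ goes back to Bramson \cite{Br}. For log-correlated Gaussian fields, convergence of the maximum to a randomly shifted Gumbel law was proved in \cite{Mad,DRZ}, and \cite{PZ} treats a non-Gaussian example from random matrix theory. The Gaussian results that we use are stated in Theorem \ref{TGMC}. For tightness we need only those of Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV1,DRSV2} and of Madaule, Rhodes and Vargas \cite{MRV}. For convergence in law we also use the extension of \cite{MRV} in the preprint \cite{BH} of Bertacco and Hairer.

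Several of our tools are borrowed. The martingale obtained by reversing the order of the particles is that of \cite{Sil}, and the passage from high moments to uniform bounds follows \cite{NST1}. Applying Lindeberg's method to a free energy is a familiar idea from spin glasses \cite{CH,Cha}. It is used in \cite{Oui} for the leading order of a log-correlated model. The point here is that, for the nonlinear Hastings-Levitov flow, it can be made accurate to order $o(1)$.

\subsection*{Organization of the paper}
Section \ref{S2} contains estimates for one particle and for the reversed flow. The theorem on boundary fluctuations is proved in Section \ref{S3}, on which the later sections do not depend. Section \ref{S4} carries out the Gaussian replacement. We use it in Section \ref{S5} to find the limit of the free energy, and pass to the outer radius in Section \ref{S6}. Section \ref{S7} lists some open problems. A localisation lemma is proved in Appendix \ref{App}.

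\section{Preliminary estimates}\label{S2}
All particles in this paper satisfy the following.

\begin{Assumption}\label{A1}
The set $P$ is symmetric about the real axis, and $1+\delta\in P\subseteq\{|z-1|\le\delta\}$ for some $\delta>0$. The map $F$ extends continuously to $\T$.
\end{Assumption}

\begin{Notation}
We always take $c$ small. The letter $C$ stands for positive absolute constants, not necessarily the same at each occurrence. Dependence on parameters is shown in brackets.
\end{Notation}

We work in logarithmic coordinates, scaled so that a particle has size of order one. Set
\[
h=\sqrt c,\qquad L=\frac{2\pi}h,\qquad f(w)=\frac1h\log\frac{F(e^{hw})}{e^{hw}},\qquad g=f-h,
\]
for $\Re w\ge0$. The function $f$ has period $iL$, non-negative real part, and mean $h$ on vertical lines. Hence
\[
\nu_c(\dd u)=\frac1{2\pi}\Re f(iu)\,\dd u,\qquad |u|\le L/2,
\]
is a symmetric probability measure, which we call the \emph{profile} of the particle. With $\hat\nu_j=\int\cos(jhu)\,\nu_c(\dd u)$, Schwarz's formula gives, for $\Re w>0$,
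\begin{equation}\label{schwarz}
f(w)=h\int\coth\frac{h(w-iu)}2\,\nu_c(\dd u),\qquad g(w)=2h\sum_{j\ge1}\hat\nu_je^{-jhw}.
\end{equation}

\begin{Lemma}\label{Lpart}
There is an absolute constant $\Lambda$ such that $|f|\le\Lambda$ and $\nu_c$ is supported in $[-\Lambda,\Lambda]$.
\end{Lemma}
\begin{proof}
By \cite[Proposition 4.1 and Corollary 4.2]{NT}, we have $\delta^2/6\le c\le3\delta^2/4$, and $|\log(F^{-1}(z)/z)+c|\le Cc/|z-1|$ for $z\in D$ with $|z-1|>2\delta$. Thus $|F^{-1}(z)/z-1|\le C\delta$ when $|z-1|\ge3\delta$. In particular $F^{-1}$ sends the crosscut $D\cap\{|z-1|=3\delta\}$ into a disc of radius $C\delta$ about $1$. The bounded part of $D$ cut off by this crosscut is then sent into the same disc. It follows that $|F(z)/z-1|\le C\delta$ on all of $D_0$, and that $|F|=1$ at the points of $\T$ outside that disc.
\end{proof}

The next lemma describes the effect of a uniformly placed particle. Put $Q(\zeta)=2h/(e^{h\zeta}-1)=2h\sum_{j\ge1}e^{-jh\zeta}$. For $r>0$ we have $\sum_{j\ge1}he^{-jhr}\le r^{-1}$ and $\sum_{j\ge1}jh^2e^{-jhr}\le r^{-2}$, so
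\begin{equation}\label{Qb}
|Q(\zeta)|\le\frac2{\Re\zeta},\qquad|Q'(\zeta)|\le\frac2{(\Re\zeta)^2}.
\end{equation}

\begin{Lemma}\label{Lone}
Let $\theta$ be uniform on $\R/L\Z$, and let $\Re z,\Re z'>0$. Then
\begin{equation}\label{gb}
\E\, g(z-i\theta)=0,\qquad|g(z)|\le\frac C{1+\Re z},\qquad\E|g(z-i\theta)|^2\le\frac{Ch}{1+\Re z}.
\end{equation}
Moreover, with $\zeta=z+\overline{z'}$,
\begin{equation}\label{gcov}
\big|\E\big[\Re g(z-i\theta)\Re g(z'-i\theta)\big]-h\Re Q(\zeta)\big|\le\frac{Ch}{(\Re\zeta)^2}.
\end{equation}
\end{Lemma}
\begin{proof}
The series in \eqref{schwarz} shows that $g$ and $g^2$ have mean zero on vertical lines, and that $|g(z)|\le2/\Re z$. Together with Lemma \ref{Lpart}, this gives the first two claims. For the third, use $\Re f\ge0$ to write $\E|g|^2=2\E(\Re g)^2=2\E[\Re g\Re f]\le2h\sup|g|$, all functions being evaluated at $z-i\theta$. By orthogonality, the expectation in \eqref{gcov} equals $2h^2\Re\sum_j\hat\nu_j^2e^{-jh\zeta}$. The bound follows since $0\le1-\hat\nu_j^2\le2\Lambda jh$.
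\end{proof}

Let $\theta_k=\Theta_k/h$ and $\phi_k(w)=w+f(w-i\theta_k)$, so that $F_k(e^{hw})=e^{h\phi_k(w)}$. Define the reversed flow and its fluctuation by
\[
Z_k=\phi_k\circ\cdots\circ\phi_1,\qquad M_k(w)=Z_k(w)-w-kh .
\]
Then $M_{k+1}-M_k=g(Z_k-i\theta_{k+1})$, so $M_k(w)$ is a martingale in $k$. The angles being exchangeable, for each fixed $n$ we have the identity in law between random functions
\begin{equation}\label{rev}
M_n(w)\overset{(d)}=\frac1{\sqrt c}\Big(\log\frac{\Phi_n(e^{hw})}{e^{hw}}-nc\Big).
\end{equation}
A bound like (b) below appears in \cite{BP} for the stationary model.

\begin{Lemma}\label{Lmom}
Let $\Re w>0$, $k\ge1$ and $y=kh$.
\begin{itemize}
\item[(a)] For $\lambda\in[0,1]$ and $r\in[0,y]$,
\[
\E e^{\lambda|M_k(w)|}\le4e^{C\lambda^2y},\qquad\bbP(|M_k(w)|>r)\le4e^{-r^2/(Cy)}.
\]
\item[(b)] For every $\lambda>0$, we have $\E e^{\lambda\Re M_k(w)}\le C(\lambda)(1+y)^{C(\lambda)}$.
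\item[(c)] If $\Re w=\s/h$ with $\s\in(0,1]$, then for $p\ge2$ and $t_0>0$,
\[
\Big\|\max_{k\le t_0/c}|M_k(w)|\Big\|_{L^p(\bbP)}\le C(p,t_0)\sqrt{\log(2/\s)}.
\]
\end{itemize}
\end{Lemma}
\begin{proof}
(a) By \eqref{gb}, each of the four martingales $N=\pm2\Re M,\pm2\Im M$ has increments bounded by $C$, with conditional variance at most $Ch$. Hence $\E e^{\lambda N_k}\le(1+C\lambda^2h)^k$. The largest of the four dominates $|M_k|$, which gives the first bound. The second follows by optimising over $\lambda$ in Markov's inequality.

(b) Let $u_k=\E e^{\lambda\Re M_k}$. By \eqref{gb},
\[
u_{k+1}\le u_k+C(\lambda)h\,\E\frac{e^{\lambda\Re M_k}}{1+\Re Z_k}.
\]
If $\Re Z_k<kh/2$ then $\Re M_k<-kh/2$. Therefore
\[
u_{k+1}\le\Big(1+\frac{2C(\lambda)h}{1+kh}\Big)u_k+C(\lambda)he^{-\lambda kh/2},
\]
and we iterate from $u_0=1$.

(c) Let $V=\sum_{0\le k<t_0/c}h/(1+\Re Z_k)$. The increments of $M$ are bounded, so Burkholder's inequality \cite[Theorem 21.1]{Bur} and \eqref{gb} bound the norm in question by $C(p)(1+\|V\|_{p/2}^{1/2})$. When $|M_k|\le kh/2$ we have $\Re Z_k\ge\s/h+kh/2$. By (a), then,
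\[
\|V\|_{p/2}\le\sum_{0\le k<t_0/c}\Big(\frac h{1+\s/h+kh/2}+4he^{-kh/(Cp)}\Big)\le C(p,t_0)\log(2/\s).\qedhere
\]
\end{proof}

\section{The fluctuation process on $\sH_s$}\label{S3}
Let $\sH$ be the space of holomorphic functions on $D_0$ which vanish at $\infty$, with the topology of uniform convergence on $\{|z|\ge r\}$ for each $r>1$. We start from the following result (see also \cite{NST1}).

\begin{Theorem}[Silvestri \cite{Sil}]\label{TSil}
As $c\to0$, $\cF_c$ converges in law in $D([0,\infty),\sH)$ to the continuous process $\cF$ of \eqref{limit}.
\end{Theorem}

For $s>0$, let $\sH_s$ consist of those $\psi\in\sH$ for which $\s^s\sup_{|z|\ge e^\s}|\psi(z)|\to0$ as $\s\to0$. It is a separable Banach space under the norm
\[
\|\psi\|_{(s)}=\sup_{0<\s\le1}\ \s^s\sup_{|z|\ge e^\s}|\psi(z)|.
\]
If $\psi=\sum_j\psi_jz^{-j}$, Parseval's identity on the circle $\log|z|=2^{-l}$ gives
\[
\sum_{2^l\le j<2^{l+1}}|\psi_j|^2\le e^4\,2^{2ls}\|\psi\|_{(s)}^2 .
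\]
So taking boundary values maps $\sH_s$ continuously into $H^{-s'}(\T)$ for all $s'>s$. The first theorem of the introduction is thus a consequence of the next one.

\begin{Theorem}\label{Tbdry}
For every $s>0$ the process $\cF$ is continuous in $\sH_s$, and $\cF_c\to\cF$ in law in $D([0,\infty),\sH_s)$ as $c\to0$.
\end{Theorem}

The identity \eqref{rev} holds for one $n$ at a time, and $\cF_c$ is not a martingale in $t$. The main step is therefore a maximal inequality.

\begin{Lemma}\label{Lmaxi}
For $p\ge2$, $t_0>0$, $\s\in(0,1]$ and $0<\lambda\le1/\s$,
\[
\bbP\Big(\sup_{t\le t_0}\sup_{|z|\ge e^\s}|\cF_c(t,z)|>\lambda\Big)\le C(p,t_0)\,\s^{-6}\lambda^{-p}.
\]
\end{Lemma}
\begin{proof}
For $k\le l$ put
\[
M_{k,l}(w)=\phi_{k+1}\circ\cdots\circ\phi_l(w)-w-(l-k)h,\qquad M_l^*(\s)=\max_{k\le l}\sup_{\Re w\ge\s/h}|M_{k,l}(w)|.
\]
Then $\cF_c(t,e^{hw})=M_{0,\lfloor t/c\rfloor}(w)$, and $(M_{l-j,l})_{j\le l}$ has the law of $(M_j)_{j\le l}$. The function $\max_{k\le l}|M_{k,l}|^p$ is bounded, periodic and subharmonic. By the Poisson formula, its values on $\{\Re w\ge\s/h\}$ are at most $C/\s$ times its mean on $\{\Re w=\s/(2h)\}$. Lemma \ref{Lmom}(c) now yields
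\begin{equation}\label{Mstar}
\E M_l^*(\s)^p\le C(p,t_0)\s^{-2}\qquad\text{for }l\le(t_0+1)/c .
\end{equation}
If $\s^2<3h$, there are at most $C(t_0)\s^{-4}$ such values of $l$, and a union bound proves the lemma.

Suppose that $\s^2\ge3h$, so that $\lambda\le\s/(3h)$ and $q=\lfloor\s/(3c)\rfloor\ge1$. There are at most $C(t_0)/\s$ multiples $l$ of $q$ in $[0,(t_0+1)/c]$. By \eqref{Mstar}, outside an event of probability $C(p,t_0)\s^{-3}\lambda^{-p}$ we have $M_l^*(\s/3)\le\lambda/2$ for all of them. Assume this, and take $k\le t_0/c$ and $\Re w\ge\s/h$. Let $l$ be the first multiple of $q$ with $l\ge k$.

The closed disc of radius $\lambda/2$ about $w-(l-k)h$ lies in $\{\Re w'\ge\s/(3h)\}$. It is therefore mapped into itself by $w'\mapsto w-(l-k)h-M_{k,l}(w')$. By Brouwer's theorem there is a fixed point $w'$, and it satisfies $\phi_{k+1}\circ\cdots\circ\phi_l(w')=w$. Hence
\[
|M_{0,k}(w)|=|M_{0,l}(w')-M_{k,l}(w')|\le\lambda.\qedhere
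\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tbdry}]
We may assume $s\le1$. By Theorem \ref{TSil} and Skorokhod's representation, we may also assume that $\cF_c\to\cF$ almost surely, uniformly on each set $[0,t_0]\times\{|z|\ge e^\s\}$. By Fatou's lemma, the bound of Lemma \ref{Lmaxi} then holds for $\cF$ too.

Apply it with $\s=2^{-j}$, $\lambda=2^{js/2}$ and $p=14/s$, and sum over $j\ge j_0$. Writing $\s_0=2^{-j_0}$, we find that with probability at least $1-C(s,t_0)\s_0$,
\[
\sup_{t\le t_0}\sup_{|z|\ge e^\s}\big(|\cF_c(t,z)|+|\cF(t,z)|\big)\le4\s^{-s/2}\qquad\text{for all }\s\le\s_0 .
\]
On this event $\cF$ is continuous from $[0,t_0]$ to $\sH_s$, and
\[
\sup_{t\le t_0}\|\cF_c(t,\cdot)-\cF(t,\cdot)\|_{(s)}\le4\s_0^{s/2}+\sup_{t\le t_0}\sup_{|z|\ge e^{\s_0}}|\cF_c(t,z)-\cF(t,z)|.
\]
Letting $c\to0$ and then $j_0\to\infty$, the left side tends to $0$ in probability.
\end{proof}

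\section{Gaussian replacement}\label{S4}
We turn to the outer radius. Fix $\beta\ge1$ and $\eta\in(0,1]$, and consider the fields
\[
U_k(x)=\Re M_k(\eta+ix),\qquad x\in\R/L\Z .
\]
For a continuous real function $X$ on a compact interval $I$, define the free energy and the Gibbs average by
\[
\cE_\beta^I(X)=\frac1\beta\log\int_Ie^{\beta X(x)}\dd x,\qquad\langle v\rangle_X=\frac{\int_Ive^{\beta X}\dd x}{\int_Ie^{\beta X}\dd x}.
\]
We omit $I$ when it is a full period.

\begin{Notation}
For real random variables $\xi,\xi'$, let $\dist(\xi,\xi')=\sup_\varphi|\E\varphi(\xi)-\E\varphi(\xi')|$, where $\varphi$ ranges over the $C^3$ functions bounded by $1$ together with their first three derivatives. Mollification shows that the bounded Lipschitz distance lies between $\dist$ and $C\dist^{1/3}$. So $\dist$ is a complete metric for convergence in law. It does not increase when the same independent variable is added to both arguments, and $\dist(\xi,\xi')\le\E[|\xi-\xi'|\wedge2]$.
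\end{Notation}

For $0<\s\le t\le\infty$, let $G_{\s,t}$ be the smooth centred Gaussian field on $\R/2\pi\Z$ with
\begin{equation}\label{Gcov}
\E[G_{\s,t}(a)G_{\s,t}(a')]=\sum_{j\ge1}\frac{e^{-2j\s}-e^{-2jt}}j\cos j(a-a')=\int_\s^t\Re\frac2{e^{2s+i(a-a')}-1}\,\dd s .
\end{equation}
By \eqref{limit}, the field $a\mapsto\Re\cF(t,e^{\s+ia})$ has the law of $G_{\s,\s+t}$. All Gaussian fields below are taken independent of the angles $(\theta_k)$. In this section we prove the following estimate, which is uniform in $c$ and $n$.

\begin{Proposition}\label{Pswap}
Let $T\ge2^{10}$ and $n\ge k_0=\lceil T/h\rceil$. Then
\[
\dist\Big(\cE_\beta(U_n),\ \cE_\beta\big(U_{k_0}+G_{k_0c,nc}(h\,\cdot)\big)\Big)\le C(\beta)T^{-1/10}.
\]
\end{Proposition}

We begin with a Taylor expansion. Jensen's inequality, applied to the denominator of the Gibbs average, gives
\begin{equation}\label{jensen}
\langle\psi\rangle_{X+v}\le e^{-\beta\langle v\rangle_X}\langle\psi e^{\beta v}\rangle_X\qquad\text{for }\psi\ge0 .
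\end{equation}
Let $H=\varphi\circ\cE^I_\beta$, with $\varphi$ as in the definition of $\dist$. The $j$-th derivative of $s\mapsto\cE^I_\beta(X+sv)$ is $\beta^{j-1}$ times the $j$-th cumulant of $v$ under $\langle\cdot\rangle_{X+sv}$. So the third derivative of $s\mapsto H(X+sv)$ is bounded by $C\beta^2\langle|v|^3\rangle_{X+sv}$. Using \eqref{jensen}, we get
\begin{equation}\label{taylor}
\Big|H(X+v)-H(X)-\varphi'\langle v\rangle_X-\tfrac12\mathsf L_X(v\otimes v)\Big|\le C\beta^2e^{\beta\langle|v|\rangle_X}\big\langle|v|^3e^{\beta|v|}\big\rangle_X ,
\end{equation}
where
\[
\mathsf L_X(\Gamma)=\beta\varphi'\,\langle\Gamma(x,x)\rangle_X+(\varphi''-\beta\varphi')\,\langle\Gamma(x,x')\rangle_X .
\]
Here $x,x'$ are sampled independently from the Gibbs measure, and $\varphi',\varphi''$ are evaluated at $\cE^I_\beta(X)$. Suppose that $X$ is fixed and $v$ is a centred Gaussian field with variances at most $\e\le1$. By the Cauchy-Schwarz and Jensen inequalities, the right side of \eqref{taylor} then has expectation at most $C(\beta)\e^{3/2}$. A first consequence is a standard comparison.

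\begin{Lemma}\label{Lgauss}
Let $G,G'$ be continuous centred Gaussian fields on $I$, with covariances $\Gamma,\Gamma'$, independent of a continuous field $Y$. Then
\[
\dist\big(\cE_\beta^I(Y+G),\cE_\beta^I(Y+G')\big)\le C\beta\sup|\Gamma-\Gamma'| .
\]
\end{Lemma}
\begin{proof}
Write $G$ and $G'$ as sums of $N$ independent Gaussian fields with covariances $\Gamma/N$ and $\Gamma'/N$, and exchange the summands one at a time. By \eqref{taylor}, each exchange alters $\E H$ by at most $C\beta N^{-1}\sup|\Gamma-\Gamma'|+O(N^{-3/2})$. Sum, and let $N\to\infty$.
\end{proof}

The covariance of an increment of $U_k$ depends on the current position $Z_k$. We need to know that this position is close to its mean at a point sampled from the Gibbs measure, although that measure favours atypical points.

\begin{Lemma}\label{Lgibbs}
Let $y=kh\ge1$ and $\cB_k=\{x:|M_k(\eta+ix)|>y^{9/10}\}$. For any continuous field $Y$ independent of the angles,
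\[
\E\langle\one_{\cB_k}\rangle_{Y+U_k}\le C(\beta)y^{-2}.
\]
\end{Lemma}
\begin{proof}
By conditioning we may take $Y$ deterministic. Jensen's inequality and Lemma \ref{Lmom}(a), with $\lambda=y^{-1/2}$, give
\[
\bbP\big(\langle U_k\rangle_Y<-y^{2/3}\big)\le e^{-y^{1/6}}\big\langle\E e^{-\lambda U_k}\big\rangle_Y\le Ce^{-y^{1/6}}.
\]
On the complementary event, \eqref{jensen} bounds $\langle\one_{\cB_k}\rangle_{Y+U_k}$ by $e^{\beta y^{2/3}}\langle\one_{\cB_k}e^{\beta U_k}\rangle_Y$. By Cauchy-Schwarz and Lemma \ref{Lmom}(a),(b), the expectation of this is at most
\[
C(\beta)(1+y)^{C(\beta)}\exp\big(\beta y^{2/3}-y^{4/5}/C\big).
\]
Both bounds decay faster than any power of $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pswap}]
For $k_0<j\le n$, let $\gamma_j$ be independent fields with the laws of $G_{(j-1)c,jc}(h\,\cdot)$. The fields $X_k=U_k+\sum_{j=k+1}^n\gamma_j$, $k_0\le k\le n$, interpolate between the two in the statement. Fix $k_0\le k<n$ and put $y=kh\ge T$. Write
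\[
X=U_k+\sum_{j=k+2}^n\gamma_j,\qquad v(x)=\Re g\big(Z_k(\eta+ix)-i\theta_{k+1}\big),
\]
so that $X_{k+1}=X+v$ and $X_k=X+\gamma_{k+1}$.

Condition on $\theta_1,\dots,\theta_k$ and on $(\gamma_j)_{j\ge k+2}$. This fixes $X$ and $\cB_k$, and leaves $v$ and $\gamma_{k+1}$ centred. Let $\Gamma$ and $\Gamma'$ be their conditional covariances. By \eqref{Gcov},
\[
\Gamma'(x,x')=\int_y^{y+h}\Re Q\big(2y'+i(x-x')\big)\dd y' ,
\]
so $|\Gamma'|\le h/y$. Also $|\Gamma|\le Ch$, by \eqref{gb}.

Now let $x,x'\notin\cB_k$. Since $y^{9/10}\le y/2$, both $Z_k(\eta+ix)$ and $Z_k(\eta+ix')$ have real part at least $y/2$. Moreover $Z_k(\eta+ix)+\overline{Z_k(\eta+ix')}$ is within $6y^{9/10}$ of $2y'+i(x-x')$, for all $y'\in[y,y+h]$. So \eqref{Qb} and \eqref{gcov} give $|\Gamma-\Gamma'|(x,x')\le Chy^{9/10-2}$. Using \eqref{gb} for the third moment, we conclude that for all $x,x'$,
\begin{align*}
|\Gamma-\Gamma'|(x,x')&\le Ch\big(y^{-11/10}+\one_{\cB_k}(x)+\one_{\cB_k}(x')\big),\\
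\E\big[|v(x)|^3\,\big|\,\theta_1,\dots,\theta_k\big]&\le Ch\big(y^{-2}+\one_{\cB_k}(x)\big).
\end{align*}

Apply \eqref{taylor} to $v$ and to $\gamma_{k+1}$. The linear terms have mean zero. Since $|v|\le C$, the remainder for $v$ is at most $C(\beta)\langle|v|^3\rangle_X$. The remainder for $\gamma_{k+1}$ has mean at most $C(\beta)(h/y)^{3/2}$. With Lemma \ref{Lgibbs}, this gives
\[
|\E H(X_{k+1})-\E H(X_k)|\le C(\beta)h\big(y^{-11/10}+\E\langle\one_{\cB_k}\rangle_X\big)\le C(\beta)h(kh)^{-11/10}.
\]
Summing over $k\ge k_0$ finishes the proof.
\end{proof}

\section{Fluctuations of the free energy}\label{S5}
For convergence in law we need the particles to have a scaling limit, in the following sense.

\begin{Assumption}\label{A2}
The profiles $\nu_c$ converge weakly to a probability measure $\nu$.
\end{Assumption}

\begin{Remark}
By Lemma \ref{Lpart}, every sequence of particles has a subsequence satisfying Assumption \ref{A2}. For slits, $(F(z)+1)^2/F(z)=e^c(z+1)^2/z$. In our coordinates this reads $\cosh\frac h2(w+f(w))=e^{c/2}\cosh\frac h2w$, so $f(w)\to\sqrt{w^2+4}-w$. The assumption then holds with $\nu$ the semicircle law on $[-2,2]$.
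\end{Remark}

For $\alpha\in(0,1)$, let $S_\alpha$ be a positive stable variable with $\E e^{-\lambda S_\alpha}=e^{-\lambda^\alpha}$, independent of everything else.

\begin{Proposition}\label{Pfree}
Fix $\beta>\sqrt2$ and $\eta\in(0,1]$, and set $\alpha=\sqrt2/\beta$. Let $c\to0$ and $nc\to t\in(0,\infty]$. Then $\cE_\beta(U_n)-m_c$ is tight. Under Assumption \ref{A2}, there is a constant $b=b(\beta,\eta,\nu)$ such that
\[
\cE_\beta(U_n)-m_c\longrightarrow b+\frac1{\sqrt2}\log\big(\cZ_tS_\alpha^\alpha\big)\qquad\text{in law.}
\]
\end{Proposition}

We approximate the Gaussian part in Proposition \ref{Pswap} by a star-scale invariant field, and $U_{k_0}$ by a field with finite range of dependence. Known results then apply.

\subsection{The Gaussian scales}
Let $\mathfrak K:\R\to[0,1]$ be smooth, even, positive definite and supported in $(-1,1)$, with $\mathfrak K(0)=1$. The associated star-scale invariant field at depth $\tau$ is the centred Gaussian field $X^\star_\tau$ on $\R$ with covariance $\int_0^\tau\mathfrak K(e^r(u-u'))\dd r$. Limits of random measures below are in law, for the vague topology, as $\tau\to\infty$.

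\begin{Theorem}[\cite{DRSV1,DRSV2,MRV,BH}]\label{TGMC}\leavevmode
\begin{itemize}
\item[(a)] The measures $\sqrt\tau\,e^{\sqrt2X^\star_\tau(u)-\tau}\dd u$ converge to a random Radon measure $\mu$, which almost surely has full support and no atoms.
\item[(b)] Let $\beta>\sqrt2$ and $\alpha=\sqrt2/\beta$. Let $V$ be a continuous stationary field on $\R$, independent of $X^\star$, such that $V(0)$ has all exponential moments. Assume that the restrictions of $V$ to any two sets at distance greater than $1$ are independent. Then the measures
\[
e^\tau\exp\big\{\beta\big(X^\star_\tau(u)+V(e^\tau u)-m(\tau)\big)\big\}\dd u
\]
converge to a random measure $\mu_V$. There is a constant $\lambda_V\in(0,\infty)$ such that, for all continuous compactly supported $\psi\ge0$,
\[
\E\exp\Big(-\int\psi\,\dd\mu_V\Big)=\E\exp\Big(-\lambda_V\int\psi^\alpha\dd\mu\Big).
\]
\end{itemize}
\end{Theorem}

Part (a) is from \cite{DRSV1,DRSV2}. Part (b) with $V=0$ is the freezing theorem of \cite{MRV}. For general $V$ it is the case of one field, in dimension one, of the convergence theorem in \cite[Section 2.2]{BH}.

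Neither $\mu$ nor $\mu_V$ charges a given point. So the convergence extends to integrals over a compact interval $J'$ of a positive continuous function $\psi$. By conditioning, $\psi$ may be random, provided it is independent of $X^\star$ and $V$. Comparing Laplace transforms, we also have
\begin{equation}\label{stable}
\int_{J'}\psi\,\dd\mu_V\overset{(d)}=\Big(\lambda_V\int_{J'}\psi^\alpha\dd\mu\Big)^{1/\alpha}S_\alpha .
\end{equation}

Fix a function $\chi$ with the properties required of $\mathfrak K$, for instance the normalised self-convolution of an even bump. Given $t\in(0,\infty]$, take $R\ge1$ so large that $\rho=1/(2R^2)<t$, and use the kernel
\[
\mathfrak K(u)=\frac{\chi(u)}{1+R^2u^2},
\]
which is a product of positive definite functions. For $\s<\rho$ put $\tau=\log(\rho/\s)$ and
\[
G_\s^R(a)=X^\star_\tau(Ra)+G_{\rho,t}(a),\qquad a\in J=[0,2\pi-1/R],
\]
the two summands being independent.

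\begin{Lemma}\label{Lstar}
If $\s\to0$, $\s'/\s\to1$ and $t'\to t$, then the covariances of $G_{\s',t'}$ and $G_\s^R$ differ by at most $C/R+o(1)$, uniformly on $J\times J$.
\end{Lemma}
\begin{proof}
The integrand in \eqref{Gcov} is bounded by $2/(e^{2s}-1)$, so we may take $\s'=\s$ and $t'=t$. It remains to compare $G_{\s,\rho}$ with $X^\star_\tau(R\,\cdot)$. Let $d\in[0,\pi]$ be the distance on the circle between $a,a'\in J$. Since $2/(e^\zeta-1)-2/\zeta$ is bounded on $\{|\zeta|\le5\}$, the two covariances are
\[
\int_\s^\rho\frac1{1+(d/2s)^2}\frac{\dd s}s+O(\rho)\qquad\text{and}\qquad\int_\s^\rho\frac{\chi(d/(2Rs))}{1+(d/2s)^2}\frac{\dd s}s .
\]
For the second we substituted $s=\rho e^{-r}$ and replaced $|a-a'|$ by $d$. This is allowed: if the two differ, both are at least $1/R$ and the integrand vanishes for both. As $1-\chi(u)\le C|u|$, the difference is at most
\[
C\rho+\int_0^\infty\frac{1-\chi(u/R)}{1+u^2}\frac{\dd u}u\le\frac CR .\qedhere
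\]
\end{proof}

Removing a short arc has little effect on the free energy. Indeed, let $X$ be a stationary field on a circle, and let the arc $I$ omit a fraction $1/(2\pi R)$ of that circle. The Gibbs mass $q$ of the omitted part has mean $1/(2\pi R)$ by symmetry, and $\cE_\beta(X)-\cE_\beta^I(X)=-\beta^{-1}\log(1-q)$. Since $2\wedge|\log(1-q)|\le Cq$,
\begin{equation}\label{cut}
\dist\big(\cE_\beta(X),\cE^I_\beta(X)\big)\le C/R .
\end{equation}

\begin{Lemma}\label{LZ}
The limit in law \eqref{Zt} exists, and $0<\cZ_t<\infty$ almost surely. Moreover,
\[
\dist\Big(\frac{\log\cZ_t}{\sqrt2},\frac{\log\cZ_t^R}{\sqrt2}\Big)\le\frac CR,\qquad\text{where}\quad\cZ_t^R=\frac\rho R\int_{RJ}e^{\sqrt2G_{\rho,t}(u/R)}\mu(\dd u).
\]
\end{Lemma}
\begin{proof}
Let $\cZ_{t,\s}$ be the expression under the limit in \eqref{Zt}, and let
\[
\cZ_{t,\s}^R=\s\sqrt{\log(1/\s)}\int_Je^{\sqrt2G^R_\s(a)}\dd a .
\]
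Apply \eqref{cut} and Lemmas \ref{Lgauss} and \ref{Lstar} with $\beta=\sqrt2$. They show that $2^{-1/2}\log\cZ_{t,\s}$ and $2^{-1/2}\log\cZ^R_{t,\s}$ are at distance at most $C/R+o(1)$ as $\s\to0$. Since $\s=\rho e^{-\tau}$, Theorem \ref{TGMC}(a) gives $\cZ^R_{t,\s}\to\cZ_t^R\in(0,\infty)$ in law. As $R$ is arbitrarily large, the laws of $2^{-1/2}\log\cZ_{t,\s}$ are Cauchy for $\dist$, and all claims follow.
\end{proof}

\subsection{The particle scale}
Under Assumption \ref{A2}, formula \eqref{schwarz} shows that
\[
f(w)\longrightarrow f_\nu(w)=\int\frac2{w-iu}\,\nu(\dd u)
\]
locally uniformly on $\{\Re w>0\}$. In particular $|f_\nu|\le\Lambda$ and $\Re f_\nu\ge0$.

Take a Poisson process of intensity $1/(2\pi)$ on $\R\times[0,T]$. Given $x\in\R$, start from $\eta+ix$. For each Poisson point $(\theta,s)$, in order of increasing $s$, apply the map
\[
z\mapsto z+\chi\Big(\frac{\theta-x}{RT}\Big)f_\nu(z-i\theta).
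\]
Only the finitely many points with $|\theta-x|<RT$ have any effect. Let $W(x)$ be the real part of the final position, minus $\eta+T$. Then $W$ is a continuous stationary field with range of dependence $2RT$, and its law does not involve $c$. It has all exponential moments, because $W(x)+T$ lies between $0$ and $\Lambda$ times a Poisson variable.

\begin{Lemma}\label{Lloc}
Suppose that Assumption \ref{A2} holds, and fix $T,\beta,\eta$. For each $R$ and all small $c$, the fields $U=U_{k_0}$ and $W$ can be coupled on $I=J/h$ in such a way that
\[
\lim_{R\to\infty}\limsup_{c\to0}\ \sup_{x\in I}\ \E\Big[\big(e^{\beta U(x)}+e^{\beta W(x)}\big)|U(x)-W(x)|\Big]=0 .
\]
\end{Lemma}

The proof is a Gr\"onwall argument, given in Appendix \ref{App}.

\subsection{Proof of Proposition \ref{Pfree}}
We shall use the following observation twice.

\begin{Lemma}\label{Lshift}
Let $\xi_c$ and $\Xi$ be real random variables. Suppose that constants $b_j$ satisfy $\lim_{j\to\infty}\limsup_{c\to0}\dist(\xi_c,b_j+\Xi)=0$. Then $b_j$ has a finite limit $b$, and $\xi_c\to b+\Xi$ in law.
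\end{Lemma}
\begin{proof}
By the triangle inequality, $\dist(b_j-b_l+\Xi,\Xi)\to0$ as $j,l\to\infty$. This forces $b_j-b_l\to0$, and the rest is immediate.
\end{proof}

Fix $T\ge2^{10}$ and $R$. Put $\s=Th$, so that $k_0c/\s\to1$, and let $Y(x)=G^R_\s(hx)$ on $I=J/h$. Combining Proposition \ref{Pswap}, the bound \eqref{cut}, and Lemmas \ref{Lgauss} and \ref{Lstar}, we obtain
\begin{equation}\label{red}
\limsup_{c\to0}\dist\big(\cE_\beta(U_n),\cE_\beta^I(Y+U_{k_0})\big)\le C(\beta)\big(T^{-1/10}+R^{-1}\big).
\end{equation}

Let $W'$ be either $0$ or $W$, independent of $Y$. The field $V=W'(2RT\,\cdot)$ satisfies the hypotheses of Theorem \ref{TGMC}(b). Since $1/(Rh)=2RTe^\tau$, the substitution $u=Rhx$ gives
\[
\cE^I_\beta(Y+W')=\frac1\beta\log\Big(2RT\int_{RJ}e^{\beta G_{\rho,t}(u/R)}\,e^\tau e^{\beta(X^\star_\tau(u)+V(e^\tau u))}\dd u\Big).
\]
Also $m(\tau)-m_c\to\sqrt2\log(\rho/T)$. By Theorem \ref{TGMC}(b) and \eqref{stable}, therefore,
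\begin{equation}\label{conv}
\cE^I_\beta(Y+W')-m_c\longrightarrow b_{T,R}(W')+\frac1{\sqrt2}\log\big(\cZ^R_tS_\alpha^\alpha\big)
\end{equation}
in law, for a finite constant $b_{T,R}(W')$ which does not depend on $t$.

\emph{Tightness.} We have
\[
\cE^I_\beta(Y+U_{k_0})-\cE^I_\beta(Y)=\beta^{-1}\log\langle e^{\beta U_{k_0}}\rangle_Y .
\]
This is at least $-T-1$, since $\Re f\ge0$ gives $U_{k_0}\ge-k_0h$. It is tight from above by Lemma \ref{Lmom}(b). Together with \eqref{conv} for $W'=0$, this shows that $\cE^I_\beta(Y+U_{k_0})-m_c$ is tight. The right side of \eqref{red} can be made arbitrarily small. Hence the laws of $\cE_\beta(U_n)-m_c$ form a totally bounded set for the complete metric $\dist$, and so they are tight.

\emph{Convergence.} Take the coupling of Lemma \ref{Lloc}, independently of $Y$. The free energy is convex, and $U,W\ge-T-1$. Thus
\begin{align*}
|\cE^I_\beta(Y+U)-\cE^I_\beta(Y+W)|&\le\langle|U-W|\rangle_{Y+U}+\langle|U-W|\rangle_{Y+W}\\
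&\le e^{\beta(T+1)}\big\langle(e^{\beta U}+e^{\beta W})|U-W|\big\rangle_Y .
\end{align*}
By Lemma \ref{Lloc}, the expectation of the last expression vanishes as $c\to0$ and then $R\to\infty$. With \eqref{red}, \eqref{conv} and Lemma \ref{LZ}, this gives
\[
\limsup_{R\to\infty}\limsup_{c\to0}\dist\Big(\cE_\beta(U_n)-m_c,\ b_{T,R}(W)+\frac1{\sqrt2}\log(\cZ_tS_\alpha^\alpha)\Big)\le C(\beta)T^{-1/10}.
\]
Lemma \ref{Lshift} now yields the convergence. The constant is $b=\lim_T\limsup_Rb_{T,R}(W)$, which does not depend on $t$. \qed

\section{Fluctuations of the outer radius}\label{S6}

\begin{Theorem}\label{Tmax}
Let $c\to0$ and $nc\to t\in(0,\infty]$, and set $\xi_c=c^{-1/2}(\log r_n-nc)-m_c$.
\begin{itemize}
\item[(i)] Under Assumption \ref{A1}, the variables $\xi_c$ are tight.
\item[(ii)] If Assumption \ref{A2} also holds, there is a constant $\kappa\in\R$, depending only on $\nu$, such that
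\[
\bbP(\xi_c\le x)\longrightarrow\E\exp\big(-\cZ_t\,e^{-\sqrt2(x-\kappa)}\big)\qquad\text{for all }x\in\R.
\]
\end{itemize}
\end{Theorem}

In particular, under Assumption \ref{A1} alone, all subsequential limits of $\xi_c$ are translates of a single law.

Put $\mm(r)=\max_x\Re M_n(r+ix)$ for $r\ge0$. By \eqref{rev}, $\xi_c$ has the law of $\mm(0)-m_c$. The link with the free energy is the following deterministic inequality, in which $\cE_\beta$ stands for $\cE_\beta(U_n)$.

\begin{Lemma}\label{Lsoft}
For all $\beta\ge2$ and $\eta\in(0,1]$,
\[
|\mm(0)-\cE_\beta|\le2\eta+\frac1\beta\Big(\log\frac1\eta+4|\cE_2-\cE_4|\Big).
\]
\end{Lemma}
\begin{proof}
The conformal map $F_n\circ\cdots\circ F_1$ sends $e^{hr}\T$ to a curve which surrounds the image of $\T$. Hence $\mm(0)\le\mm(r)+r$. The function $e^{\beta\Re M_n}$ is bounded, periodic and subharmonic, so the Poisson formula gives
\[
e^{\beta\mm(2\eta)}\le\frac{\coth(h\eta/2)}L\int_0^Le^{\beta U_n(x)}\dd x\le\frac1\eta\,e^{\beta\cE_\beta}.
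\]
Therefore $\mm(0)\le\cE_\beta+2\eta+\beta^{-1}\log(1/\eta)$.

In the other direction, integrating $e^{\beta U_n}\le e^{(\beta-2)\mm(\eta)}e^{2U_n}$ gives
\[
\cE_\beta\le\mm(\eta)+\frac2\beta\big(\cE_2-\mm(\eta)\big).
\]
The case $\beta=4$ of this inequality reads $\cE_2-\mm(\eta)\le2(\cE_2-\cE_4)$. Finally $\mm(\eta)\le\mm(0)$ by the maximum principle. So $\cE_\beta\le\mm(0)+4\beta^{-1}(\cE_2-\cE_4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmax}]
For each $\eta$, Proposition \ref{Pfree} shows that $\cE_2-m_c$ and $\cE_4-m_c$ are tight, and hence so is $\cE_2-\cE_4$. Part (i) follows from Lemma \ref{Lsoft} with $\beta=2$ and $\eta=1$. The same lemma gives
\[
\limsup_{\beta\to\infty}\limsup_{c\to0}\dist(\xi_c,\cE_\beta-m_c)\le2\eta .
\]
As $\alpha\to0$, we have $\E S_\alpha^{-\alpha q}=\Gamma(1+q)/\Gamma(1+\alpha q)\to\Gamma(1+q)$ for all $q>0$. So $S_\alpha^{-\alpha}$ converges in law to a standard exponential variable $\mathbf e$, which we take independent of $\cZ_t$. Under Assumption \ref{A2}, Proposition \ref{Pfree} then yields
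\[
\limsup_{\beta\to\infty}\limsup_{c\to0}\dist\Big(\xi_c,\ b(\beta,\eta,\nu)+\frac1{\sqrt2}\log\frac{\cZ_t}{\mathbf e}\Big)\le2\eta .
\]
By Lemma \ref{Lshift}, $\xi_c$ converges in law to $\kappa+2^{-1/2}\log(\cZ_t/\mathbf e)$, where $\kappa=\lim_{\eta\to0}\limsup_{\beta\to\infty}b(\beta,\eta,\nu)$ is finite. This variable has the continuous distribution function stated in (ii).
\end{proof}

\begin{Remark}
For $t=\infty$, the field $\Re\cF(t,\cdot)$ has covariance $-\log|z-z'|$ on $\T$. The mass of its critical chaos is known to be a multiple of the reciprocal of an exponential variable, as a consequence of the Fyodorov-Bouchaud formula proved by Remy \cite{Rem}. See \cite{Pow} for the equivalence of the usual normalisations at criticality. When $nc\to\infty$, the limit of $\sqrt2\,\xi_c$ is thus, up to a shift, the sum of two independent standard Gumbel variables.
\end{Remark}

\section{Further developments}\label{S7}

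\subsection*{The constant $\kappa$}
Our proof obtains $\kappa$ as an iterated limit and gives no formula for it, even for slits. One may ask which profile $\nu$ makes it largest, that is, which particles of a given capacity produce the longest protrusions.

\subsection*{The radius as a process}
Theorem \ref{Tmax} concerns one time, because it rests on the reversal \eqref{rev}. The joint law of the outer radius at several times remains open, and so does the motion of the extreme point around the circle.

\subsection*{Models with feedback}
For the regularised models of \cite{NST1,NST2} the particles are no longer exchangeable, and there is no reversed flow. It would be interesting to find a substitute for Proposition \ref{Pswap} in that setting.

\appendix
\section{Proof of Lemma \ref{Lloc}}\label{App}

\emph{The coupling.} Let $k_1$ be a Poisson variable of mean $T/h$, independent of the angles. Then $\theta_1,\dots,\theta_{k_1}$ have the law of the positions, in time order, of a Poisson process of intensity $1/(2\pi)$ on $(\R/L\Z)\times[0,T]$. Since $I$ has length $L-1/(Rh)$, its $RT$-neighbourhood embeds in $\R/L\Z$ for small $c$. We use these points to construct $W$ on $I$.

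By rotation invariance, the law of $(U(x),W(x))$ does not depend on $x$. So take $x=0$, represent $\theta_k$ in $[-L/2,L/2)$, and put $\omega(\theta)=\chi(\theta/(RT))$. Write $Z_k=Z_k(\eta)$, and define
\[
\tilde Z_0=\eta,\qquad\tilde Z_{k+1}=\tilde Z_k+\omega(\theta_{k+1})f_\nu(\tilde Z_k-i\theta_{k+1}).
\]
Both sequences stay in $\{\Re z\ge\eta\}$, and
\[
U(0)=\Re Z_{k_0}-\eta-k_0h,\qquad W(0)=\Re\tilde Z_{k_1}-\eta-T .
\]

\emph{Reduction to convergence in probability.} We have $\int_\R\Re f_\nu(z-i\theta)\dd\theta=2\pi$ for $\Re z>0$. So the increments of $\Re\tilde Z_k$, like those of $\Re Z_k$, lie in $[0,\Lambda]$ and have conditional mean at most $h$. For every $\lambda>0$, it follows that
\[
\E e^{\lambda(W(0)+T)}\le\E(1+C(\lambda)h)^{k_1}=e^{C(\lambda)T},
\]
and similarly for $U(0)$. Both variables are at least $-T-1$. Hence $(e^{\beta U(0)}+e^{\beta W(0)})|U(0)-W(0)|$ is uniformly integrable, over all $c$ and $R$. Moreover $k_0h\to T$, and
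\[
\bbP(\tilde Z_{k_1}\ne\tilde Z_{k_0})\le\frac{2RT}L\,\E|k_1-k_0|\le\frac{RTh}\pi\big(1+\sqrt{T/h}\big)\longrightarrow0
\]
as $c\to0$. With $\Delta_k=Z_k-\tilde Z_k$, it therefore suffices to show that $\Delta_{k_0}\to0$ in probability, as $c\to0$ and then $R\to\infty$.

\emph{The error in one step.} Fix $N>1$, and let $\mathcal K=\{z:\Re z\ge\eta,\ |z|\le N\}$. With $\theta$ uniform on $[-L/2,L/2)$, put
\[
e(z,\theta)=f(z-i\theta)-\omega(\theta)f_\nu(z-i\theta),\qquad\e=\sup_{z\in\mathcal K}\Big\{\frac{|\E e(z,\theta)|}h+\Big(\frac{\E|e(z,\theta)|^2}h\Big)^{1/2}\Big\}.
\]
We claim that
\begin{equation}\label{eps}
\lim_{R\to\infty}\limsup_{c\to0}\e=0 .
\end{equation}
The function $\omega$ is even, and $\int_\R2\zeta(\zeta^2+\theta^2)^{-1}\dd\theta=2\pi$ for $\Re\zeta>0$. So, once $RT\le L/2$,
\[
\frac{\E e(z,\theta)}h=\frac1{2\pi}\int\!\!\int_\R(1-\omega(\theta))\frac{2(z-iu)}{(z-iu)^2+\theta^2}\,\dd\theta\,\nu(\dd u).
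\]
This tends to $0$ as $R\to\infty$, uniformly on $\mathcal K$. Next, \eqref{schwarz} and Lemma \ref{Lpart} give, for small $c$,
\[
|f(z-i\theta)|+|f_\nu(z-i\theta)|\le\frac{C(\eta,N)}{1+|\theta|},\qquad z\in\mathcal K,\ |\theta|\le L/2 .
\]
Since $f\to f_\nu$ locally uniformly, dominated convergence yields
\[
\limsup_{c\to0}\sup_{z\in\mathcal K}\frac{\E|e(z,\theta)|^2}h\le C(\eta,N)\int_\R\frac{(1-\omega(\theta))^2}{(1+|\theta|)^2}\dd\theta .
\]
This also tends to $0$ as $R\to\infty$, which proves \eqref{eps}.

\emph{Conclusion.} Let $k_*$ be the first $k$ with $|Z_k|>N$. By Doob's inequality and \eqref{gb}, $\bbP(k_*\le k_0)\le C(T)/N^2$. We have
\[
\Delta_{k+1}-\Delta_k=e(Z_k,\theta_{k+1})+\omega(\theta_{k+1})\big[f_\nu(Z_k-i\theta_{k+1})-f_\nu(\tilde Z_k-i\theta_{k+1})\big].
\]
Also $\int_\R|f_\nu'(z-i\theta)|^q\dd\theta\le C(\eta)$ for $q=1,2$ and $\Re z\ge\eta$. On $\{k<k_*\}$, the conditional mean of $\Delta_{k+1}-\Delta_k$ thus has modulus at most $C(\eta)h(\e+|\Delta_k|)$. Its conditional second moment is at most $C(\eta)h(\e^2+|\Delta_k|^2)$. Consequently
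\[
\E|\Delta_{(k+1)\wedge k_*}|^2\le(1+C(\eta)h)\,\E|\Delta_{k\wedge k_*}|^2+C(\eta)h\e^2,
\]
and so $\E|\Delta_{k_0\wedge k_*}|^2\le C(\eta,T)\e^2$. For every $r>0$ we obtain
\[
\bbP(|\Delta_{k_0}|>r)\le\frac{C(T)}{N^2}+\frac{C(\eta,T)\e^2}{r^2}.
\]
Let $c\to0$, then $R\to\infty$ using \eqref{eps}, and finally $N\to\infty$. \qed

\end{document}
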